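\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\dee}{{\mathrm d}}

\begin{document}

\title[Spectra of periodic manifolds]
{Spectra of periodic manifolds: \\ eigenvalues have infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The point spectrum of the Laplace--Beltrami operator on an infinite normal covering of a closed manifold is studied. It is proved to be empty for a generic metric in every conformal class. No assumption is made on the dimension, the curvature or the group of deck transformations, so the result applies to every non-compact universal covering. The exceptional metrics have infinite codimension: a single generic conformal factor removes the eigenvalues from all members of any given finite-parameter family. For periodic Schr\"odinger operators it is shown that a generic potential produces no eigenvalues at any non-zero value of the coupling constant.
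\end{abstract}

\maketitle

\section{Introduction}

A basic principle of solid state physics says that a perfect crystal cannot bind a particle. Its mathematical form is the theorem of Thomas \cite{Thomas}: a Schr\"odinger operator in Euclidean space with a periodic potential has no square integrable eigenfunctions.

The geometric counterpart of a crystal is a {\it periodic manifold}, that is, an infinite normal covering $X$ of a closed Riemannian manifold $M$. The main example is the universal covering. It is an old problem to decide when the Laplace--Beltrami operator of $X$ has eigenvalues. We refer to Kobayashi, Ono and Sunada \cite{KOS} and to Kuchment's survey \cite{Ku}, and to \cite{SY} for Yau's related questions about complete manifolds. Eigenvalues do occur on some abelian coverings (see \cite{KOS} and the example in section 2), so no analogue of Thomas' theorem can hold for all coverings and all metrics.

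The positive results known to us need a special group or a special geometry. For periodic metrics on $\R^n$ eigenvalues have been excluded when $n=2$ \cite{Morame} and in the presence of a reflection symmetry \cite{Fried}. Both proofs rest on Floquet theory. On Hadamard manifolds they have been excluded under suitable curvature conditions \cite{DG}, and for certain homogeneous and asymptotically harmonic spaces \cite{BMP}. More is known about graphs. There a generic periodic operator has no eigenvalues if the group is $\Z^d$ \cite{FK,FL} or the covering is a tree \cite{BGM}. Recent results for hyperbolic tilings and indicable groups can be found in \cite{Bord,Nach}.

In this paper we solve the generic form of the problem for all periodic manifolds. We prove that for any closed $M$ and any infinite normal covering $X$, a generic metric on $M$ has no eigenvalues on $X$. This holds within each conformal class, in the sense of both category and measure. It also holds for whole families of metrics depending on finitely many parameters (Theorem \ref{metrics}). A similar statement is true for potentials (Theorem \ref{potentials}). We do not decide the question for an individual metric. In particular, we do not show that {\it every} negatively curved metric is free of eigenvalues on the universal covering.

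Generic properties of eigenvalues were studied by Uhlenbeck \cite{Uhl} on closed manifolds and by Zelditch \cite{Zel} on finite coverings, where the issue is the irreducibility of the eigenspaces. The removal of embedded eigenvalues by a generic perturbation is familiar from the work of Colin de Verdi\`ere \cite{CdV} on cusps and of Agmon, Herbst and Skibsted \cite{AHS}. We borrow from these papers the general plan of combining perturbation formulas with unique continuation. In our situation, however, an eigenvalue has infinite multiplicity, and nothing is known about the spectrum around it. We deal with this by doing second order perturbation theory in the topology of convergence in measure, in which the reduced resolvent always makes sense. Rapidly oscillating potentials then show that an eigenspace which survives too many perturbations must contain an irreducible representation of the deck group. For an infinite group this is impossible.

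The paper is organised as follows. In section 2 we fix the setting and give an example. In section 3 we recall the von Neumann dimension and derive the perturbation formula. Section 4 deals with the two-point function of an eigenspace, and section 5 with the effect of oscillating potentials. In section 6 we prove a general theorem on families of operators, which is applied to metrics and potentials in section 7.

\section{Periodic manifolds}

Throughout, $M$ is a closed connected manifold of dimension $n\ge 2$, and $X\to M$ is a connected normal covering with an {\it infinite} group of deck transformations $\Gamma$. Functions, metrics and differential operators on $M$ are identified with their lifts to $X$. We write $C^\infty(M)$ for the space of real smooth functions and call its elements {\it potentials}. The sign of the Laplace--Beltrami operator is chosen so that $\Delta_g\ge0$. Eigenvalues and kernels always refer to $L^2(X)$.

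Fix a smooth positive density $\dee x$ on $M$. By a {\it periodic operator} we mean a differential operator on $M$ of order at most two, which has smooth real coefficients and is formally self-adjoint with respect to $\dee x$. Its norm as a map from the Sobolev space $H^2(X)$ to $L^2(X)$ is denoted by $\|\cdot\|_*$. We call such an operator {\it elliptic} if its principal part is $-g^{ij}\partial_i\partial_j$ for some Riemannian metric $g$. Every Schr\"odinger operator $\Delta_g+V$ takes this form after conjugation by $(\dee\,{\rm vol}_g/\dee x)^{1/2}$.

An elliptic periodic operator $L$ is self-adjoint on $H^2(X)$. By periodicity, the local elliptic estimates add up to
\begin{equation}
\label{elliptic}
\|u\|_{H^{2r}(X)}\le C_r\,(\|L^ru\|+\|u\|),\qquad r=1,2,\dots
\end{equation}

We use the following notion of smallness. A subset of a separable real Fr\'echet space is {\it negligible} if it is meagre and has measure zero for every Borel probability measure which is quasi-invariant under translations by a dense linear subspace. Gaussian measures of full support are of this kind. A countable union of negligible sets is negligible, and the complement of a negligible set is dense.

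\medskip
\noindent{\bf Example.} Let $M$ be the mapping torus of a matrix from $SL(2,\Z)$ with eigenvalues $e^{\pm\mu}$, $\mu>0$. Its infinite cyclic covering $X=T^2\times\R$ carries the periodic metric
$$
e^{-2\mu z}\dee u^2+e^{2\mu z}\dee v^2+\dee z^2,
$$
where $u,v$ are linear coordinates along the eigendirections. As shown in \cite[section 5]{BDV}, on every non-trivial character of $T^2$ the Laplace--Beltrami operator reduces to
$$
-\frac{\dee^2}{\dee z^2}+\alpha e^{2\mu z}+\beta e^{-2\mu z},\qquad \alpha,\beta>0.
$$
This operator has discrete spectrum, so $X$ has infinitely many eigenvalues. The same is true after adding any periodic potential which depends only on $z$. Eigenvalues can therefore persist along an infinite-dimensional space of perturbations.

\section{Von Neumann dimension and convergence in measure}

We begin with some standard facts from \cite{Atiyah} and \cite{Nelson}.

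Let $\cM$ be the von Neumann algebra of bounded operators on $L^2(X)$ commuting with $\Gamma$. It has a faithful normal semifinite trace $\tau(T)={\rm Tr}\,(1_DT1_D)$, where $D$ is a fundamental domain. Put $\|T\|_2^2=\tau(T^*T)$. If $L$ is an elliptic periodic operator, then its spectral projections for bounded sets have finite trace. Denote by $P$ the orthogonal projection onto $\ker L$. The number
$$
d(L)=\tau(P)
$$
is the {\it von Neumann dimension} of the kernel. It vanishes only if $\ker L=0$.

A closed densely defined operator $T$ affiliated with $\cM$ is called {\it measurable} if $\tau(1_{(s,\infty)}(|T|))<\infty$ for some $s$. One says that $T_j\to0$ {\it in measure} if $\tau(1_{(s,\infty)}(|T_j|))\to0$ for all $s>0$. The measurable operators form an algebra containing $\cM$. Convergence in measure makes it a Hausdorff topological vector space, in which multiplication is jointly continuous. In particular, its finite-dimensional subspaces are closed. Convergence in the operator norm, or in $\|\cdot\|_2$, implies convergence in measure.

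The only unbounded measurable operator we need is the {\it reduced resolvent}
$$
R=r(L),\qquad r(s)=1/s\ \text{ for } s\ne0,\quad r(0)=0.
$$
It is measurable because the projection $Q=1_{[-1,1]}(L)$ has finite trace. We have
\begin{equation}
\label{split}
R=R_0+QRQ,\qquad \|R_0\|\le1,\qquad R_0L=1-Q\ \text{ on } H^2(X),
\end{equation}
where $R_0=R(1-Q)$. By (\ref{elliptic}), both $P$ and $Q$ map $L^2(X)$ boundedly into every $H^r(X)$.

Now let $L_j$ be elliptic periodic operators with $\|L_j-L\|_*\to0$, and let $P_j$ be the projections onto their kernels. On $\ker L_j$ we have $L=L-L_j$. Hence (\ref{elliptic}) with $r=1$ shows that the maps $P_j:L^2\to H^2$ are uniformly bounded for large $j$, and consequently $\|LP_j\|\to0$.

\begin{lemma}
\label{semi}
We have $\limsup d(L_j)\le d(L)$. If $d(L_j)\to d(L)$, then $P_j\to P$ in measure.
\end{lemma}

{\it Proof.} For $\eta>0$ let $Q_\eta$ and $Q'_\eta$ be the spectral projections of $L$ for the sets $0<|s|\le\eta$ and $|s|>\eta$. Then
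\begin{align*}
\tau(P_j)&=\|PP_j\|_2^2+\|Q_\eta P_j\|_2^2+\|Q'_\eta P_j\|_2^2\\
&\le\tau(PP_j)+\tau(Q_\eta)+\eta^{-2}\|LP_j\|^2\,\tau(P_j).
\end{align*}
Since $\tau(PP_j)\le\tau(P)$, the numbers $\tau(P_j)$ are bounded. By normality, $\tau(Q_\eta)\to0$ as $\eta\to0$. It follows that $\tau(P_j)-\tau(PP_j)\to0$, which gives the first claim. The second follows from $\|P_j-P\|_2^2=\tau(P_j)+\tau(P)-2\tau(PP_j)$. \qed

\medskip
The next lemma replaces the usual first and second order perturbation formulas.

\begin{lemma}
\label{pert}
Let $L_j=L+t_jW_j$, where $t_j>0$, $t_j\to0$, and $\|W_j-W\|_*\to0$ for some potential $W$. If $d(L_j)\to d(L)$, then $PWP=0$ and
$$
t_j^{-1}(PW_jP)\,P_j\longrightarrow PWRWP\quad\text{in measure}.
$$
\end{lemma}

{\it Proof.} We have $\|(W_j-W)P_j\|\to0$, so $W_jP_j\to WP$ in measure by Lemma \ref{semi}. The bounded operator $B_j=(W_jP)^*$ extends $PW_j$ and tends to $PW$ in norm. Applying $P$ and $R$ to the identity $LP_j=-t_jW_jP_j$, we get
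$$
PW_jP_j=0,\qquad (1-P)P_j=-t_jRW_jP_j.
$$
The first equation gives $PWP=0$ in the limit. Together they give
$$
0=B_jP_j=(PW_jP)P_j-t_jB_jRW_jP_j,
$$
and it remains to use the continuity of multiplication. \qed

\section{The two-point function of the kernel}

In this and the next section $L$ is a fixed elliptic periodic operator with $\ker L\ne0$. Lengths and gradients refer to the metric given by its principal part.

Let $\cE$ be the real Hilbert space of real functions in $\ker L$. Let $\cS$ be the real Banach space of self-adjoint operators $T=PTP\in\cM$ which commute with complex conjugation. We identify $T$ with the quadratic form $T[\phi]=\langle T\phi,\phi\rangle$ on $\cE$. In this way $\cS$ is isometric to the space of all bounded $\Gamma$-invariant quadratic forms on $\cE$.

For $x,y\in X$ put
\begin{equation}
\label{K}
K(x,y)[\phi]=\sum_{\gamma\in\Gamma}\phi(\gamma x)\,\phi(\gamma y),\qquad\phi\in\cE.
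\end{equation}
By (\ref{elliptic}) and the Sobolev inequality, $\sum_\gamma\|\phi\circ\gamma\|^2_{C^r(B)}\le C_{r,B}\|\phi\|^2$ for every ball $B\subset X$ and every $r$. Hence $K$ is a smooth map from $X\times X$ to $\cS$. Clearly
$$
K(x,y)=K(y,x),\qquad L_yK(x,y)=0.
$$

The assumption that $\Gamma$ is infinite enters the study of $K$ only through the following well-known fact.

\begin{lemma}
\label{reducible}
Every non-zero closed $\Gamma$-invariant subspace of $\cE$ is an orthogonal sum of two such subspaces.
\end{lemma}

{\it Proof.} Suppose that some subspace is irreducible over $\R$. By the spectral theorem, all symmetric operators in its commutant are scalars. Applying this to $T^*T$ and $TT^*$, we see that the commutant is a real Banach division algebra. It is finite-dimensional by the Gelfand--Mazur theorem. Therefore the complexification of our subspace contains an irreducible unitary representation $\pi$.

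Since $L^2(X)$ is a multiple of $\ell^2(\Gamma)$, the representation $\pi$ is square integrable. By the Schur orthogonality relations \cite[Chapter 14]{Dix}, there is $\rho>0$ such that the matrix elements $\sqrt\rho\,\pi_{ij}(\gamma)$ are orthonormal in $\ell^2(\Gamma)$. Bessel's inequality for the delta function at the identity gives $\rho\dim\pi\le1$, so $\dim\pi<\infty$. Adding the squared norms of all the matrix elements, we obtain $\rho\,|\Gamma|\dim\pi=(\dim\pi)^2$. This is impossible for infinite $\Gamma$. \qed

\begin{lemma}
\label{infinite}
The values of $K$ span an infinite-dimensional subspace of $\cS$.
\end{lemma}

{\it Proof.} Suppose that the span has finite dimension $q$. By Lemma \ref{reducible} there are mutually orthogonal non-zero closed invariant subspaces $\cE_0,\dots,\cE_q$ of $\cE$. Let $\Pi_i$ be the orthogonal projection of $L^2(X,\R)$ onto $\cE_i$. Choose compactly supported continuous functions $f_i$ with $\phi_i=\Pi_if_i\ne0$.

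The $q+1$ functionals $T\mapsto T[\phi_i]$ are linearly dependent on the span. Thus $\sum_ic_iK(x,y)[\phi_i]=0$ for all $x,y$, where the constants $c_i$ are not all zero. Integrating against $h(x)h(y)$, with $h$ real, continuous and compactly supported, we find
\begin{equation}
\label{relation}
\sum_{i=0}^qc_i\sum_{\gamma\in\Gamma}\langle\phi_i\circ\gamma,h\rangle^2=0.
\end{equation}
The inner sum equals $\sum_\gamma\langle f_i\circ\gamma,\Pi_ih\rangle^2$. It is at most $C\|h\|^2$, because the supports of the functions $f_i\circ\gamma$ have bounded overlap. Hence (\ref{relation}) extends to all $h\in L^2(X,\R)$. For $h=\phi_l$ the inner sums with $i\ne l$ vanish, while the one with $i=l$ is at least $\|\phi_l\|^4$. So $c_l=0$ for all $l$, which is a contradiction. \qed

\medskip
Now fix a finite-dimensional subspace $\cF\subset\cS$, and let $\bar K$ be the image of $K$ in the Banach space $\cS/\cF$. By Lemma \ref{infinite}, $\bar K$ is not identically zero.

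Aronszajn's theorem \cite{Aron} says that a solution of $Lu=0$ on a connected manifold which vanishes to infinite order at a point is zero. Apply it to the compositions of $\bar K(x,\cdot)$ with continuous linear functionals. We see that for some $x$ the function $\bar K(x,\cdot)$ has finite order of vanishing at the point $x$ itself. Let $\nu\ge0$ be the least of these orders over all $x\in X$. In local coordinates we then have, locally uniformly in $x$,
\begin{equation}
\label{taylor}
\bar K(x,x+v)=s_x(v)+O(|v|^{\nu+1}).
\end{equation}
Here $s_x$ is a homogeneous polynomial of degree $\nu$ on $T_xX$ with values in $\cS/\cF$, depending continuously on $x$. The lowest order term of the equation $L_y\bar K=0$ says that $s_x$ is harmonic. The symmetry of $\bar K$ gives $s_x(-v)=s_x(v)$. We summarise this as follows.

\begin{prop}
\label{jet}
For every finite-dimensional $\cF\subset\cS$ there is an even integer $\nu\ge0$ such that (\ref{taylor}) holds at all points of $X$, the polynomials $s_x$ are harmonic, and $s_{x_0}\ne0$ for some $x_0$.
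\end{prop}

\section{Rapidly oscillating potentials}

We now show that the polynomials $s_x$ can be read off from the second order term $PWRWP$. We keep $\cF$, $\nu$ and $x_0$ from Proposition \ref{jet}.

Take a neighbourhood $U$ of $x_0$ which projects injectively to $M$. Shrinking it, choose a real smooth function $\varphi$ on $U$ with
$$
p=|\nabla\varphi|^2>0,\qquad s_{x_0}(\nabla\varphi(x_0))\ne0.
$$
If a non-zero real function $a\in C_c^\infty(U)$ is supported close enough to $x_0$, then the element
\begin{equation}
\label{T}
\bar T=(-1)^{\nu/2}\,2^{\nu-1}\,\nu!\int_Ua^2\,p^{-\nu-1}\,s_x(\nabla\varphi)\,\dee x
\end{equation}
of $\cS/\cF$ is non-zero. Fix such a function $a$ and a representative $T\in\cS\setminus\cF$ of $\bar T$. We extend $\varphi$ periodically to $\Gamma U$ and regard $a$ as a potential.

Suppose that $h$ is supported in the support of the periodic function $a$. Integration by parts along $\nabla\varphi$ gives, for real $N$ with $|N|\ge1$ and every $r$,
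\begin{equation}
\label{osc}
\Bigl|\int_Xe^{iN\varphi}hh'\,\dee x\Bigr|\le C_r|N|^{-r}\|h\|_{H^r}\|h'\|_{H^r}.
\end{equation}
Since $Q$ is self-adjoint and maps $L^2$ to $H^r$, this implies
\begin{equation}
\label{Qosc}
\|Q(e^{iN\varphi}h)\|\le C'_r|N|^{-r}\|h\|_{H^r}.
\end{equation}

On such functions $L$ can be inverted by the WKB method. We have
$$
e^{-iN\varphi}Le^{iN\varphi}=N^2p-iNY+L,
$$
where $Y$ is the sum of the vector field $2\nabla\varphi$ and a real function. Define real differential operators $A_j$ on $\Gamma U$ by
\begin{equation}
\label{rec}
A_{-1}=0,\qquad A_0=p^{-1},\qquad A_j=p^{-1}(YA_{j-1}+LA_{j-2}).
\end{equation}
The order of $A_j$ is at most $j$. For $\phi\in\cE$ and any $J\ge1$ the recursion gives
$$
L\Bigl(e^{iN\varphi}\sum_{j<J}i^jN^{-2-j}A_j(a\phi)\Bigr)=e^{iN\varphi}a\phi+O(|N|^{-J}\|\phi\|)
$$
in $L^2(X)$. Here we used that all Sobolev norms are equivalent on $\cE$. Take $J=\nu+3$ and apply $R_0$. By (\ref{split}) and (\ref{Qosc}),
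\begin{equation}
\label{wkb}
R_0(e^{iN\varphi}a\phi)=e^{iN\varphi}\sum_{j=0}^{\nu}i^jN^{-2-j}A_j(a\phi)+O(|N|^{-\nu-3}\|\phi\|)
\end{equation}
for both signs of $N$.

The coefficients of this expansion define elements $T_j\in\cS$ by
$$
T_j[\phi]=\int_Xa\phi\,A_j(a\phi)\,\dee x.
$$
Summing over the translates of $U$, we can express them through the two-point function (\ref{K}):
$$
T_j=\int_Ua(x)\,\Bigl[(A_j)_y\bigl(a(y)K(x,y)\bigr)\Bigr]_{y=x}\dee x.
$$
It follows from (\ref{taylor}) that $T_j\in\cF$ for $j<\nu$.

For $j=\nu$ only the principal part of $A_\nu$, applied to $s_x$, contributes modulo $\cF$. By (\ref{rec}), this principal part is $p^{-\nu-1}(2\nabla\varphi\cdot\partial)^\nu$ plus a multiple of the Laplacian of $T_xX$. The latter annihilates the harmonic polynomial $s_x$. Since $(v\cdot\partial)^\nu s_x=\nu!\,s_x(v)$, comparison with (\ref{T}) shows that
\begin{equation}
\label{Tj}
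T_j\equiv0\ \ (j<\nu),\qquad \tfrac12(-1)^{\nu/2}\,T_\nu\equiv T\pmod{\cF}.
\end{equation}

\begin{prop}
\label{second}
For every finite-dimensional $\cF\subset\cS$ and every $m\ge1$ there is an $m$-dimensional space of potentials, all of whose non-zero elements $W$ satisfy
$$
PWRWP\notin\cF.
$$
\end{prop}

{\it Proof.} For large $N>0$ and a unit vector $c\in\R^m$ consider the potential
$$
W=W_{N,c}=\sum_{l=1}^mc_l\,(lN)^{1+\nu/2}\,a\cos(lN\varphi).
$$
We compute $\langle R_0W\phi,W\phi\rangle$ for $\phi\in\cE$ by writing the cosines as sums of exponentials and using (\ref{wkb}). The remainder in (\ref{wkb}) contributes $O(N^{-1}\|\phi\|^2)$. By (\ref{osc}), so do all the products in which the exponentials do not cancel. In the remaining products the frequencies $lN$ and $-lN$ give equal contributions for even $j$ and opposite ones for odd $j$. Therefore
$$
PWR_0WP=\frac12\sum_{l=1}^mc_l^2\sum_{\substack{0\le j\le\nu\\ j\ {\rm even}}}(-1)^{j/2}(lN)^{\nu-j}\,T_j+O(N^{-1})
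$$
in the norm of $\cS$, uniformly in $c$. By (\ref{split}) and (\ref{Tj}) this gives
\begin{equation}
\label{main}
PWRWP=T+F_{N,c}+O(N^{-1})+(PWQ)R(QWP),\qquad F_{N,c}\in\cF.
\end{equation}
By (\ref{Qosc}), $\|PWQ\|=\|QWP\|\to0$ uniformly in $c$. So the last term of (\ref{main}) tends to zero in measure as $N\to\infty$, however $c$ depends on $N$.

Suppose that the left-hand side of (\ref{main}) belongs to $\cF$ for a sequence $N\to\infty$ and some unit vectors $c=c(N)$. Then $T$ is a limit in measure of elements of $\cF$. This is impossible, since $\cF$ is closed and $T\notin\cF$. Hence for large $N$ we have $PW_{N,c}RW_{N,c}P\notin\cF$ for all unit vectors $c$. In particular, $W_{N,c}\ne0$, so these potentials span a space of dimension $m$. \qed

\section{Families of periodic operators}

Let $\cB$ be a separable real Fr\'echet space and let $\Omega\subset\R^k$ be open. Consider elliptic periodic operators $L(b,\theta)$, $b\in\cB$, $\theta\in\Omega$. One should think of $b$ as a perturbation which we are free to choose, and of $\theta$ as the spectral parameter together with any other parameters which we cannot control. We call the family {\it ample} if the following conditions hold.
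\begin{enumerate}
\item The coefficients of $L(b,\theta)$ depend continuously on $(b,\theta)$ in the $C^\infty$ topology. They are jointly smooth in $(x,b,\theta)$ when $b$ ranges over any finite-dimensional affine subspace.
\item The difference $L(b',\theta)-L(b,\theta)$ is always a potential.
\item At every point the derivative $\partial_bL:\cB\to C^\infty(M)$ is continuous and has dense range.
\end{enumerate}
We write $d(b,\theta)$ for $d(L(b,\theta))$. By Lemma \ref{semi} this function is upper semicontinuous. The next statement says that it drops by a definite amount throughout a truncated cone around some $m$-dimensional subspace.

\begin{prop}
\label{cone}
Let the family be ample, let $\cB_0\subset\cB$ be dense and let $m\ge1$. If $d(b,\theta)>0$, then there are linearly independent $b_1,\dots,b_m\in\cB_0$ and rational $\delta,\varepsilon>0$ such that
\begin{equation}
\label{drop}
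d(b,\theta)\ge\delta>d\Bigl(b+\sum_{l=1}^mc_lb_l,\ \theta'\Bigr)
\end{equation}
for all $c\in\R^m$ and $\theta'\in\Omega$ with $0<|c|\le\varepsilon$ and $|\theta'-\theta|\le\varepsilon|c|$.
\end{prop}

{\it Proof.} Put $L=L(b,\theta)$. Let $\cF\subset\cS$ be the linear span of the operators $PWP$, $W\in C^\infty(M)$, and of the $k$ operators $P(\partial_{\theta_i}L)P$. There are two cases.

(a) The space $\cF$ is infinite-dimensional. Call a potential $W$ {\it effective} if $PWP\ne0$.

(b) The space $\cF$ is finite-dimensional. Call $W$ {\it effective} if $PWRWP\notin\cF$.

In both cases there is an $m$-dimensional space of potentials whose non-zero elements are effective. In case (a) this holds because the map $W\mapsto PWP$ has infinite rank, and in case (b) it is Proposition \ref{second}. In both cases the set of effective potentials is open in the uniform norm and invariant under multiplication by non-zero constants. By condition (3) and the compactness of the unit sphere in $\R^m$, we can choose $b_1,\dots,b_m\in\cB_0$ so that $\partial_bL\cdot\sum c_lb_l$ is effective for every $c\ne0$. These vectors are necessarily independent.

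Suppose that no $\delta$ and $\varepsilon$ are suitable. Letting $\delta\uparrow d(b,\theta)$ and $\varepsilon\to0$, we find $c^{(j)}\in\R^m$ and $\theta^{(j)}\in\Omega$ with
$$
0<t_j=|c^{(j)}|\to0,\qquad|\theta^{(j)}-\theta|=o(t_j),
$$
such that the operators $L_j=L(b+\sum c^{(j)}_lb_l,\theta^{(j)})$ satisfy $\liminf d(L_j)\ge d(L)$. By Lemma \ref{semi}, $d(L_j)\to d(L)$. After passing to a subsequence, $c^{(j)}/t_j$ converges to a unit vector. Then $W_j=(L_j-L)/t_j$ converges in $\|\cdot\|_*$ to an effective potential $W$. Lemma \ref{pert} gives $PWP=0$, which is a contradiction in case (a).

In case (b) we note that $L_j-L(b,\theta^{(j)})$ is a potential by condition (2), while
$$
L(b,\theta^{(j)})-L=\sum_{i=1}^k(\theta^{(j)}_i-\theta_i)\,\partial_{\theta_i}L+o(t_j^2).
$$
Hence $t_j^{-1}PW_jP=F_j+o(1)$ in norm, with $F_j\in\cF$. By Lemma \ref{pert},
$$
F_jP_j\longrightarrow PWRWP\quad\text{in measure}.
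$$
The sequence $F_j$ is bounded. Otherwise a subsequence of $F_j/\|F_j\|$ would converge to some $F\in\cF$ of norm one, and dividing the last relation by $\|F_j\|$ would give $F=FP=0$. So we may assume that $F_j\to F\in\cF$. Then $PWRWP=FP=F$ lies in $\cF$, although $W$ is effective. \qed

\begin{theorem}
\label{general}
For an ample family the set
$$
\Sigma=\{b\in\cB:\ \ker L(b,\theta)\ne0\ \text{ for some }\theta\in\Omega\}
$$
is negligible.
\end{theorem}

{\it Proof.} Take $m=k+1$ and a countable dense set $\cB_0$. There are countably many possible choices of $(b_1,\dots,b_m,\delta,\varepsilon)$ in Proposition \ref{cone}. For one such choice, let $Z$ be the set of all $(b,\theta)$ for which the conclusion of that proposition holds, and let $S$ be its projection to $\cB$. The set $\Sigma$ is the union of these sets $S$.

The set $C=\{d\ge\delta\}$ is closed in $\cB\times\Omega$. A point of $C$ lies outside $Z$ if and only if it satisfies a closed condition for some $(c,\theta')$ in a $\sigma$-compact set. So $C\setminus Z$ is a countable union of closed sets, and $Z$ is Borel. Hence $S$ is a Souslin set. It therefore has the Baire property and is universally measurable \cite{Kechris}.

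Consider an affine subspace $\{b+\sum c_lb_l\}$ with coordinates $c\in\R^m$. Let $(c,\theta)$ and $(c',\theta')$ be two points of $Z$ lying over it, with $|c-c'|\le\varepsilon$. Both belong to $C$, so (\ref{drop}) forces
$$
|c-c'|\le\varepsilon^{-1}|\theta-\theta'|.
$$
Thus the intersection of $S$ with our subspace is a countable union of Lipschitz images of bounded subsets of $\R^k$. The closure of each such image has measure zero in $\R^{k+1}$. It follows that the intersection is both meagre and null.

The span of $b_1,\dots,b_m$ has a closed complement in $\cB$. A subset of a product of Polish spaces which has the Baire property and meagre sections is meagre (the Kuratowski--Ulam theorem \cite{Kechris}). So $S$ is meagre, and hence so is $\Sigma$.

Finally, let $\sigma$ be a Borel probability measure which is quasi-invariant under a dense linear subspace. We may choose $\cB_0$ inside this subspace. By Fubini's theorem,
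$$
\int_{\R^m}\sigma\Bigl(S-\sum c_lb_l\Bigr)\,\dee c=0.
$$
So one of these translates of $S$ has measure zero, and then $\sigma(S)=0$ by quasi-invariance. Hence $\sigma(\Sigma)=0$. \qed

\section{Generic metrics and potentials}

From now on $\cB$ is any separable Fr\'echet space which is continuously and densely embedded in $C^\infty(M)$, for instance $C^\infty(M)$ itself.

Let $g$ be a metric on $M$, let $\omega\in\cB$, and put $g'=e^{2\omega}g$, $f=e^{(n-2)\omega/2}$. Then
\begin{equation}
\label{conf}
e^{2\omega}\Delta_{g'}u=\Delta_gu-(n-2)\langle\nabla\omega,\nabla u\rangle_g=f^{-1}\Delta_g(fu)-(f^{-1}\Delta_gf)\,u.
\end{equation}
The manifold $X$ is complete and has infinite volume, so all eigenvalues of $\Delta_{g'}$ are positive. By (\ref{conf}), a number $E>0$ is an eigenvalue if and only if the Schr\"odinger operator
\begin{equation}
\label{schr}
\Delta_g-f^{-1}(\Delta_gf)-Ee^{2\omega}
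\end{equation}
has a non-trivial kernel. Here $\omega$ enters only through the potential. Using (\ref{conf}) once more, we find that the derivative of this potential in the direction $h\in\cB$ is
$$
-e^{2\omega}\Bigl(\frac{n-2}{2}\,\Delta_{g'}+2E\Bigr)h.
$$
For $n\ge2$ and $E>0$ the operator in this formula is an automorphism of $C^\infty(M)$.

Now let $g=g_s$ depend smoothly on $s\in\R^q$, and put $b=\omega$, $\theta=(s,E)$. After the conjugation described in section 2, the operators (\ref{schr}) form an ample family. Theorem \ref{general} gives our main result.

\begin{theorem}
\label{metrics}
Let $X$ be an infinite normal covering of a closed manifold $M$, and let $g_s$, $s\in\R^q$, $q\ge0$, be a smooth family of Riemannian metrics on $M$. Then for all $\omega\in\cB$ outside a negligible set, none of the metrics $e^{2\omega}g_s$, $s\in\R^q$, has an eigenfunction of the Laplace--Beltrami operator in $L^2(X)$.
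\end{theorem}

The case $q=0$ is the statement about a single conformal class. The freedom in the choice of $q$ is what we mean by infinite codimension.

\begin{cor}
\label{residual}
Let $M$ be a closed manifold with infinite fundamental group. The metrics whose universal covering has no eigenvalues form a dense $G_\delta$ set in the space of all smooth metrics on $M$. In particular, they form a dense $G_\delta$ set in the space of negatively curved metrics. If $M$ is real analytic, then the real analytic metrics with this property are dense as well.
\end{cor}

{\it Proof.} By Lemma \ref{semi}, the metrics with an eigenvalue in $[0,j]$ of von Neumann dimension at least $1/j$ form a closed set. So our set is a $G_\delta$, and it is dense by Theorem \ref{metrics}. Negativity of the sectional curvature is an open condition. For the last claim, approximate a given metric by an analytic metric $g$. Then apply Theorem \ref{metrics} to the Hilbert space $\cB=e^{-\Delta_g}L^2(M,\R)$, which consists of analytic functions. \qed

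\medskip
The same metrics have small multiplicities on finite coverings. Let $M_j$ be the coverings of $M$ given by a decreasing sequence of normal subgroups of finite index in $\pi_1(M)$ with trivial intersection. Denote their degrees by $N_j$.

\begin{cor}
For the metrics of Corollary \ref{residual} and any fixed $\Lambda$, the largest multiplicity of an eigenvalue of $M_j$ in $[0,\Lambda]$ is $o(N_j)$.
\end{cor}

{\it Proof.} The eigenvalue counting measures of $M_j$, divided by $N_j$, converge on continuous compactly supported functions to the measure $I\mapsto\tau(1_I(\Delta))$ of the universal covering \cite{Don}. A bounded sequence of eigenvalues with multiplicities at least $\delta N_j$ would give this measure an atom. \qed

\medskip
Let us now keep the metric fixed. The operators $\Delta_g+\kappa V-E$, with $b=V$ and $\theta=(\kappa,E)$, $\kappa\ne0$, clearly form an ample family. So Theorem \ref{general} also gives the following analogue of Thomas' theorem.

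\begin{theorem}
\label{potentials}
Let $X$ be an infinite normal covering of a closed Riemannian manifold $(M,g)$. For all $V\in\cB$ outside a negligible set, none of the operators $\Delta_g+\kappa V$, $\kappa\in\R\setminus\{0\}$, has an eigenfunction in $L^2(X)$.
\end{theorem}

This applies, for instance, to hyperbolic space of any dimension, with potentials invariant under a torsion-free cocompact lattice.

\medskip
{\bf Remark.} The example of section 2 shows that the value $\kappa=0$ has to be excluded. It also shows that the exceptional set may contain an infinite-dimensional linear space. So it is not enough to assume that $\cB$ is infinite-dimensional instead of dense.

\section{Concluding remarks}

The exceptional sets in our theorems depend on the covering. Since negligible sets are closed under countable unions, any countable collection of coverings can be treated at once. An example is the collection of all infinite normal coverings with finitely presented deck group. We do not know whether a generic metric works for all infinite normal coverings simultaneously.

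When $\Gamma$ is abelian there is no singular continuous spectrum (see \cite{Ku}), so the operators of Theorems \ref{metrics} and \ref{potentials} have purely absolutely continuous spectrum. For other groups our argument gives no information about the singular continuous part.

Finally, the method shows that an eigenvalue is always unstable, but it cannot tell whether a given metric has one. It would be very interesting to know whether the exceptional set of Corollary \ref{residual} contains a negatively curved metric in dimension three or higher.

\end{document}
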